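\documentclass[a4paper,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\cD}{\mathbb{D}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\w}{\omega}
\newcommand{\bd}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\Int}{\operatorname{int}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}

\begin{document}

\title{Connected summands of symplectic and $b$-symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a closed oriented manifold of dimension $2n\geq 6$ is a connected summand of a closed symplectic manifold if and only if the complement of a point in it is almost complex. The same condition characterizes the summands of closed orientable $b$-symplectic manifolds with non-empty singular locus. The fundamental group is arbitrary, and the other summand can be taken simply connected. For instance, every closed spin$^c$ six-manifold becomes symplectic after connected sum with a hypersurface of large degree in $\CP^4$.
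\end{abstract}

\maketitle

\section{Introduction and statement of main results}

A Poisson bivector $\pi$ on a manifold of dimension $2n$ is the inverse of a symplectic form when $\bigwedge^n\pi$ has no zeros. Guillemin, Miranda and Pires \cite{GMP} studied the case in which the zeros are as mild as possible.

\begin{definition}
A Poisson structure $\pi$ is {\bf $b$-symplectic} if $\bigwedge^n\pi$ vanishes transversally. The zero set of $\bigwedge^n\pi$ is its {\bf singular locus}.
\end{definition}

Frejlich, Mart\'inez Torres and Miranda \cite{FMM} asked which manifolds admit such a structure. For open orientable manifolds they showed that it is necessary and sufficient to be stably almost complex, in parallel with Gromov's theorem for symplectic forms. Closed manifolds must also satisfy cohomological conditions \cite{Cav,MO}. In dimension at least six no further obstruction is known, and the existence problem is open already for symplectic forms (see \cite{Gh} for a recent account).

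The cohomological conditions can always be met by adding a suitable summand. This leads to the following form of the existence problem:

\begin{enumerate}
\item[(P)] Which closed manifolds are connected summands of a closed symplectic, or $b$-symplectic, manifold?
\end{enumerate}

In dimension four, gauge theory gives strong restrictions. By Taubes' theorem \cite{Ta}, a sum of two manifolds with $b_2^+>0$ is never symplectic, so that $T^4\# T^4$ is a summand of no closed symplectic manifold. Our first result solves (P) for oriented manifolds in all higher dimensions, and shows that no obstruction of this kind exists there.

\begin{theoremA}
For a closed, connected, oriented manifold $N$ of dimension $2n\geq 6$, the following are equivalent:
\begin{enumerate}
\item[(i)] the complement of a point in $N$ is almost complex;
\item[(ii)] $N\# Q$ is symplectic, for some closed oriented $Q$;
\item[(iii)] $N\# Q$ is $b$-symplectic with non-empty singular locus, for some closed oriented $Q$.
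\end{enumerate}
When these hold, $Q$ can be chosen simply connected, and the singular locus connected.
\end{theoremA}

Under one numerical condition the summand $Q$ is explicit.

\begin{definition}
A closed, connected, oriented manifold $N^{2n}$ is {\bf balanced} if it has a stable complex structure with $c_n[N]=\chi(N)-2$.
\end{definition}

This is the condition under which connected sum with $N$ preserves the identity $c_n=\chi$ of almost complex manifolds; compare \cite{Au}. Denote by $V_d\subset\CP^{n+1}$ a smooth hypersurface of degree $d$, by $\Sigma_d\subset V_d$ a smooth hyperplane section, and by $\widetilde V_d$ the blow-up of $V_d$ along a smooth hyperplane section of $\Sigma_d$.

\begin{theoremB}
Let $N$ be a balanced manifold of dimension $2n\geq 6$. For every sufficiently large $d$:
\begin{enumerate}
\item[(a)] $N\# V_d$ has a symplectic form representing the hyperplane class of $V_d$;
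\item[(b)] $N\#\widetilde V_d$ has a $b$-symplectic structure with singular locus $\Sigma_d\times\s^1$.
\end{enumerate}
\end{theoremB}

Outside the middle degree $V_d$ has the Betti numbers of $\CP^n$, which are the smallest that a closed symplectic manifold can have. We record some consequences.

\begin{corollary}\label{cor:examples}
Let $n\geq 3$. All manifolds below are connected.
\begin{enumerate}
\item[(a)] A closed oriented six-manifold $N$ is spin$^c$ if and only if $N\# V_d$ is symplectic for all large $d$. In particular $T^6\# T^6\# V_d$ is symplectic for large $d$.
\item[(b)] If $N^{2n}$ is closed and almost complex, then $N\#(\s^2\times\s^{2n-2})\# V_d$ is symplectic for all large $d$.
\item[(c)] Every compact almost complex $2n$-manifold with non-empty boundary embeds smoothly in a closed symplectic $2n$-manifold.
\end{enumerate}
\end{corollary}

The summand $N$ is inserted in the affine part of $V_d$, where the symplectic form is exact. Let $M_d$ be the Milnor fibre of $z_1^d+\dots+z_{n+1}^d$.

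\begin{theoremC}
Let $N$ be a balanced manifold of dimension $2n\geq 6$. For every sufficiently large $d$, the Brieskorn contact manifold $\bd M_d$ has a Liouville filling diffeomorphic to $N\# M_d$.
\end{theoremC}

The closest earlier result is due to Eliashberg and Murphy \cite[Corollary 1.9]{EM}. Under condition (i), they put on $N\# Q$, for any closed symplectic $Q$, a symplectic form with one conical singularity. The link of the singularity is overtwisted, so it has no symplectic filling. For non-singular forms, Gompf \cite{Go} realized all finitely presented fundamental groups, and Fine and Panov \cite{FP} showed that every closed oriented even-dimensional manifold is the target of a map of positive degree from a closed symplectic manifold. For manifolds satisfying (i), Theorem A provides such a map of degree one, which is moreover a diffeomorphism over the complement of a point. On the $b$-symplectic side, Cavalcanti \cite{Cav} showed that simply connected four-manifolds are summands of closed $b$-symplectic ones.

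We apply the theorem of Eliashberg and Murphy two dimensions higher, to $(N\times\cD^2)\#\CP^{n+1}$, whose boundary $N\times\s^1$ becomes concave and overtwisted. In this manifold we construct a Donaldson hypersurface \cite{Do} which stays away from the boundary, by adding to Donaldson's section a term that is exponentially large there. The phase of this term can be prescribed. Letting it wind once around $\s^1$ makes the hypersurface bordant to $N\# V_k$, where $k$ is the degree. A Lefschetz theorem and Kreck's surgery theory \cite{Kr} then identify the hypersurface up to copies of $\s^n\times\s^n$. Finally, we supply those copies symplectically, by raising the degree near the hyperplane at infinity.

\begin{remark}
Taking Donaldson hypersurfaces of an auxiliary manifold of larger dimension is also the strategy of \cite{FP}. Our analysis near the boundary is a concave counterpart of arguments of Giroux--Mohsen \cite{Gi} and Giroux--Pardon \cite{GP}. The comparison of highly connected codimension-two submanifolds by surgery goes back to Freedman \cite{Fr}.
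\end{remark}

\section{Stable complex structures and Liouville cobordisms}\label{sec:ambient}

In this section we collect the homotopy theory we need and construct the ambient symplectic manifold. Throughout, $n\geq3$ and $m=n+1$. A map is {\bf $j$-connected} if it is bijective on $\pi_i$ for $i<j$ and surjective on $\pi_j$.

\subsection{Balanced manifolds}

A {\bf stable complex structure} on an oriented manifold is a complex structure on the sum of its tangent bundle and a trivial bundle, inducing the given orientation. Conjugating a trivial summand $\C$ gives a structure for the opposite orientation, with the same Chern classes. The stable tangent bundle of a connected sum is pulled back from the wedge of the summands. Hence stable complex structures on the summands determine one on the sum, and Chern numbers add.

\begin{lemma}\label{lem:destabilize}
Let $X$ be a compact, connected, oriented $2j$-manifold, and let $A\neq\bd X$ be a union of boundary components, possibly empty. Suppose a stable complex structure on $X$ is induced near $A$ by an almost complex structure. Then, up to homotopy relative to $A$, it is induced by an almost complex structure on $X$.
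\end{lemma}

\begin{proof}
The pair $(X,A)$ has a handle decomposition without handles of index $2j$. The map $SO(2j)/U(j)\to SO/U$ is $(2j-1)$-connected. So there is no obstruction.
\end{proof}

\begin{lemma}\label{lem:balanced}
Let $N^{2n}$ be closed, connected and oriented.
\begin{enumerate}
\item[(a)] If $N$ is almost complex, then $N\#(\s^2\times\s^{2n-2})$ is balanced. If moreover $n=3$, then $N$ itself is balanced.
\item[(b)] If the complement of a point in $N$ is almost complex, then $N\# N'$ is balanced for some closed, simply connected $N'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Products of spheres are stably parallelizable. Thus connected sum with $\s^2\times\s^{2n-2}$ raises $\chi-c_n$ by $2$, and connected sum with $\s^3\times\s^{2n-3}$ lowers it by $2$. This gives the first part of (a). The almost complex structure of $\s^6$ yields, after reversing the orientation, a stable complex structure with $c_3=-2$. Connected sum with it gives the second part.

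For (b), let $N^\circ$ be the complement of an open ball. Then $N\#\overline N=\bd(N^\circ\times[0,1])$ is stably complex. Perform surgery on circles in the second summand which generate its fundamental group. Since $SO/U$ is simply connected, the stable complex structure extends over the trace of the surgeries. We obtain a stably complex $N\# N''$ with $N''$ simply connected. Its number $\chi-c_n$ is even, as both terms reduce to $w_{2n}$ modulo $2$. Sums with the products of spheres above make this number equal to $2$.
\end{proof}

\subsection{The ambient manifold}\label{subsec:ambient}

Let $H_\infty=\{z_0=0\}\subset\CP^m$, and identify its complement with $\C^m$. Write $B_R\subset\C^m$ for the closed ball of radius $R$, and $U_R=\CP^m\setminus\Int B_R$. On $\C^m$ the Fubini--Study form is $\w_{\FS}=d\lambda_{\FS}$, where
\[
\lambda_{\FS}=\frac{i}{2}\,\frac{\sum_j (z_j\,d\bar z_j-\bar z_j\,dz_j)}{1+|z|^2}.
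\]
In the unitary frame $z_0/|z_0|$, the Chern connection of $\mathcal O(1)$ is $d-i\lambda_{\FS}$.

Fix a closed, connected, stably complex manifold $N^{2n}$, and set
\[
X:=(N\times\cD^2)\#\CP^m,\qquad Y:=\bd X=N\times\s^1 .
\]
To form the sum we use small oriented charts with coordinates $(x,w)\in\R^{2n}\times\C$. On $N\times\cD^2$ we take a product chart in which $w$ is the coordinate of the disc. On $\CP^m$ we take the standard chart around $0\in B_1$. The gluing map of the neck is
\begin{equation}\label{eq:neck}
(x,w)\longmapsto \frac{\varepsilon^2}{|x|^2+|w|^2}\,(x',w),
\end{equation}
where $x\mapsto x'$ is a reflection. Thus $U_1\subset X$, and for $R\geq1$ we put
\[
X_R:=X\setminus\Int U_R=(N\times\cD^2)\# B_R .
\]
Collapsing either summand gives maps $\rho:X\to N$ and $\kappa:X\to\CP^m$.

A {\bf Liouville cobordism} is a compact cobordism with a one-form $\lambda$ such that $d\lambda$ is symplectic, and the vector field dual to $\lambda$ points inwards along $\bd_-$ and outwards along $\bd_+$. We use the following result.

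\begin{theorem}[{Eliashberg--Murphy \cite[Theorem 1.1]{EM}}]\label{thm:EM}
Consider a connected cobordism of dimension at least six between non-empty contact manifolds $(\bd_\pm,\xi_\pm)$, with $\xi_-$ overtwisted. Let $\w_0$ be a nondegenerate two-form which near $\bd_\pm$ agrees with the symplectization of $\xi_\pm$. Then there is a Liouville cobordism structure $\lambda$ inducing $\xi_\pm$, with $d\lambda$ homotopic to $\w_0$ through nondegenerate forms, relative to the boundary up to positive factors.
\end{theorem}

\begin{proposition}\label{prop:ambient}
There are a symplectic form $\w$ on $X$ and a primitive $\lambda$ of $\w$ on $X\setminus H_\infty$ such that:
\begin{enumerate}
\item[(1)] $\lambda=\lambda_{\FS}$ on $U_1\setminus H_\infty$;
\item[(2)] $\lambda=r\alpha$ on a collar $Y\times[\frac12,2]$ disjoint from $U_1$, where $\alpha$ is a contact form on $Y$, $r$ is the second coordinate, and $\bd X=\{r=\frac12\}$;
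\item[(3)] $\w$ induces the stable complex structure of the connected sum.
\end{enumerate}
\end{proposition}

\begin{proof}
Regard $X_1$ as a cobordism from $Y$ to $\bd B_1$. By Lemma \ref{lem:destabilize}, its stable complex structure comes from a nondegenerate two-form $\w_0$ equal to $\w_{\FS}$ near $\bd B_1$. Every almost contact structure on a closed manifold is homotopic to an overtwisted contact structure \cite{BEM}. After a homotopy near $Y$ we may therefore assume that $\w_0$ satisfies the hypotheses of Theorem \ref{thm:EM}.

The resulting Liouville form restricts on $\bd B_1$ to $\phi\,\alpha_0$, where $\alpha_0=\lambda_{\FS}|_{\bd B_1}$ and $\phi>0$. Multiplying it by a small constant, we arrange that $\phi<1$. On $\C^m\setminus\{0\}$ we have $\lambda_{\FS}=t\alpha_0$, with $t=2|z|^2/(1+|z|^2)$. So the cobordism can be glued to $\{t\geq\phi\}\cup H_\infty\subset\CP^m$. This set is $U_1$ with a collar attached, and hence the result is diffeomorphic to $X$ relative to $U_1$. Attaching a piece of the symplectization of $Y$ to the boundary gives (2).
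\end{proof}

The trivial bundle over $X\setminus H_\infty$ with connection $d-i\lambda$, and the bundle $\mathcal O(1)$ over $U_1$, glue to a Hermitian line bundle $L\to X$ with curvature $-i\w$. We have $c_1(L)=\kappa^*h$, where $h$ is the hyperplane class. Sections of $L^k$ over $X\setminus H_\infty$ will be regarded as functions by means of this unitary trivialization.

\section{Donaldson hypersurfaces and concave boundaries}\label{sec:donaldson}

Let $u:Y=N\times\s^1\to\s^1\subset\C$ be the projection. Call a polynomial $p$ of degree $k$ on $\C^m$ {\bf generic} if its homogenization defines a smooth hypersurface $V(p)\subset\CP^m$ transverse to $H_\infty$. Generic polynomials form a connected, open and dense subset of the polynomials of degree at most $k$. The aim of this section is to prove:

\begin{theorem}\label{thm:hypersurface}
For all large $k$ there is a section $s$ of $L^k$, with zero set $D$, such that:
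\begin{enumerate}
\item[(1)] $s$ is a positive multiple of $u$ along $\bd X$;
\item[(2)] on $U_3$, $s$ is the homogenization of a generic polynomial $p$ of degree $k$;
\item[(3)] $s$ vanishes transversally, $D$ is a closed symplectic submanifold of $\Int X$, and $\nabla s$ identifies its symplectic normal bundle with $L^k|_D$, preserving orientations;
\item[(4)] the inclusion $D\to X$ is $n$-connected.
\end{enumerate}
\end{theorem}

\subsection{Transversality}

On the collar, let $\xi=\ker\alpha\cap\ker dr$. Choose an $\w$-compatible almost complex structure $J$ which is standard on $U_1$, and which on the collar preserves $\xi$ and sends $r\bd_r$ to the Reeb field of $\alpha$. Then
\[
\vartheta:=dr+ir\alpha
\]
is a nowhere vanishing form of type $(1,0)$, with kernel $\xi$.

Let $g=\w(\cdot,J\cdot)$. Unless we say otherwise, norms and distances refer to $g_k=kg$. The letters $c,C$ denote positive constants independent of $k$. A sequence $\sigma=(\sigma_k)$ of sections of $L^k$ is {\bf approximately holomorphic} if
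\[
|\sigma|+|\nabla\sigma|+|\nabla^2\sigma|\leq C,\qquad |\db\sigma|+|\nabla\db\sigma|\leq Ck^{-1/2}.
\]
This property is preserved under multiplication by a fixed smooth function. We need Mohsen's relative form of Donaldson's transversality theorem. The ambient manifold in it need not be compact.

\begin{theorem}[{Mohsen \cite[\S1 and \S2.2]{Mo}}]\label{thm:mohsen}
Let $S$ be a compact submanifold without boundary of a prequantized almost K\"ahler manifold, let $\sigma$ be approximately holomorphic, and let $\varepsilon>0$. There are $\eta>0$ and an approximately holomorphic $\sigma'$ such that, for large $k$, we have $\|\sigma'-\sigma\|_{C^1}\leq\varepsilon$ and
\[
|\sigma'|+\big|\nabla\sigma'|_{TS}\big|\geq\eta\quad\text{on } S.
\]
If $S$ is a real hypersurface, $TS$ may be replaced by $TS\cap JTS$.
\end{theorem}

To make sections holomorphic near $H_\infty$ we use a standard fact (compare \cite[\S6]{Do}), which has a short proof on projective space.

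\begin{lemma}\label{lem:bergman}
If $\tau$ is an approximately holomorphic sequence of sections of $\mathcal O(k)\to\CP^m$, there are holomorphic sections $P$ with $\|P\|_{C^2}\leq C$ and $\|P-\tau\|_{C^1}\to0$.
\end{lemma}

\begin{proof}
Let $P$ be the $L^2$-orthogonal projection of $\tau$ to the holomorphic sections. By unitary invariance it suffices to estimate $P-\tau$ at $0\in\C^m$. Write $\tau=fz_0^k$. Monomials are mutually orthogonal, so $P/z_0^k$ takes at $0$ the value $\int f\,d\mu$, where $\mu$ is the probability measure on $\C^m$ with density proportional to $(1+|z|^2)^{-k-m-1}$.

We have $|\db\tau|_g\leq C$ and $|z_0^k|=(1+|z|^2)^{-k/2}$. The Cauchy--Pompeiu formula for $\zeta\mapsto f(\zeta z)$ on the unit disc therefore gives
\[
\Big|\frac1{2\pi}\int_0^{2\pi}f(e^{it}z)\,dt-f(0)\Big|\leq C|z|(1+|z|^2)^{k/2}.
\]
Since $\mu$ is invariant under the circle action,
\[
|P-\tau|(0)\leq C\,\frac{\int_{\C^m}|z|\,(1+|z|^2)^{-k/2-m-1}}{\int_{\C^m}(1+|z|^2)^{-k-m-1}}\leq Ck^{-1/2}.
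\]
In particular $P$ is bounded, and the Cauchy estimates on balls of $g_k$-radius one bound it in $C^2$. Interpolating between the $C^0$ and $C^2$ bounds gives $|\nabla(P-\tau)|\leq Ck^{-1/4}$.
\end{proof}

\begin{lemma}\label{lem:sigma}
There are $\eta>0$ and an approximately holomorphic sequence $\sigma$ on $X$ such that, for large $k$:
\begin{enumerate}
\item[(T1)] $|\sigma|+|\nabla\sigma|\geq\eta$ on $X\setminus\{r<1\}$;
\item[(T2)] $|\sigma|+\big|\nabla\sigma|_\xi\big|\geq\eta$ on $\{r=1\}$;
\item[(T3)] $\sigma=0$ on $\{r\leq\frac23\}$, and on $U_3$ the section $\sigma$ is the homogenization of a generic polynomial.
\end{enumerate}
\end{lemma}

\begin{proof}
Rounding the corners of the boundary of $(X\setminus\{r<\frac34\})\times[0,1]$ gives a compact submanifold without boundary of $\Int X\times\C$. It contains a neighborhood of $(X\setminus\{r<1\})\times\{0\}$ in $X\times\{0\}$. Apply Theorem \ref{thm:mohsen} to this submanifold and to the zero section of the product prequantization, and restrict the result to $\Int X\times\{0\}$. This gives (T1). Apply the theorem again in $\Int X$, with $S=\{r=1\}$ and with $\varepsilon$ small enough to preserve (T1). This gives (T2). Then multiply by a fixed cut-off function which vanishes on $\{r\leq\frac23\}$ and equals one outside $\{r<\frac34\}$.

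Choose cut-off functions $\beta_1,\beta_2$, with $\beta_j$ supported in $\Int U_j$ and equal to one on $U_{j+1}$. Apply Lemma \ref{lem:bergman} to $\beta_1\sigma$, regarded as a section over $\CP^m$. After an arbitrarily small change, the resulting $P$ is the homogenization of a generic polynomial. Put $\sigma'=\sigma+\beta_2(P-\sigma)$. Then
\[
\db\sigma'=(1-\beta_2)\,\db\sigma+\db\beta_2\otimes(P-\sigma),
\]
so $\sigma'$ is approximately holomorphic. Since $\|\sigma'-\sigma\|_{C^1}\to0$, it has all three properties, with a smaller $\eta$.
\end{proof}

\subsection{Keeping away from the boundary}

Let $\beta(r)$ be a cut-off function which equals one for $r\leq\frac32$ and vanishes near $r=2$. With $\sigma$ as in Lemma \ref{lem:sigma}, define sections of $L^k$ by
\[
e_k:=\beta(r)\,u\,\exp\big(k(1-r)\big),\qquad s:=\sigma+e_k ,
\]
where $e_k$ is extended by zero outside the collar. The sequence $s$ is unbounded, so it is not approximately holomorphic. The next lemma shows that it satisfies the usual estimates at the points where they are needed.

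\begin{lemma}\label{lem:key}
For large $k$, at every point of $X$ where $|\bd s|\leq|\db s|$ we have
\[
|s|\geq\eta/2,\qquad |\nabla s|+|\nabla\db s|\leq Ck^{-1/2}.
\]
\end{lemma}

\begin{proof}
Let $x$ be such a point. Suppose first that $x$ is outside the collar, or that $r(x)\geq1+k^{-3/4}$. Then $e_k$ and its first two covariant derivatives at $x$ are bounded by $Ck\exp(-k^{1/4})$. Hence $|\db s|+|\nabla\db s|\leq Ck^{-1/2}$. By hypothesis the same bound holds for $|\nabla s|$, and so for $|\nabla\sigma|$. Now (T1) gives $|s(x)|\geq\eta/2$.

Suppose next that $r(x)<1+k^{-3/4}$. Near $x$ we have $\beta=1$ and $\nabla=d-ikr\alpha$, so that
\[
\nabla e_k=(\gamma-k\vartheta)\otimes e_k,\qquad \db e_k=\gamma^{0,1}\otimes e_k,\qquad\text{where }\gamma:=u^{-1}du .
\]
The forms $\gamma$ and $\vartheta$ do not depend on $k$. Therefore $|\gamma|\leq Ck^{-1/2}$, $|\nabla\gamma^{0,1}|\leq Ck^{-1}$ and $ck^{1/2}\leq|k\vartheta|\leq Ck^{1/2}$. Since $\vartheta$ vanishes on $\xi$, we get
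\begin{equation}\label{eq:barrier}
\begin{gathered}
|\bd e_k|\geq ck^{1/2}|e_k|,\qquad |\nabla\db e_k|\leq C|e_k|,\\
|\db e_k|+\big|\nabla e_k|_\xi\big|\leq Ck^{-1/2}|e_k|.
\end{gathered}
\end{equation}
At $x$ the hypothesis yields
\[
ck^{1/2}|e_k|-C\leq|\bd s|\leq|\db s|\leq Ck^{-1/2}(1+|e_k|),
\]
and hence $|e_k(x)|\leq Ck^{-1/2}$. By \eqref{eq:barrier} it follows that $|\db s|+|\nabla\db s|\leq Ck^{-1/2}$, and then $|\nabla s|\leq Ck^{-1/2}$. Using \eqref{eq:barrier} once more, $\big|\nabla\sigma|_\xi\big|\leq Ck^{-1/2}$ at $x$.

Since $|e_k(x)|<1$, we have $1<r(x)<1+k^{-3/4}$. So $x$ is at distance at most $Ck^{-1/4}$ from $\{r=1\}$. The function $|\sigma|+\big|\nabla\sigma|_\xi\big|$ is $C$-Lipschitz on the collar. Thus (T2) gives $|\sigma(x)|\geq\eta-Ck^{-1/4}$, and $|s(x)|\geq\eta/2$ for large $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hypersurface}]
Properties (1) and (2) follow from (T3). By Lemma \ref{lem:key}, we have $|\db s|<|\bd s|$ along $D$. A real linear map $\C^m\to\C$ whose antilinear part is smaller than its linear part is surjective and has symplectic kernel \cite[\S1]{Do}. Scaling the antilinear part down to zero shows that it preserves the orientation of the symplectic normal plane. This proves (3).

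For (4) we follow Donaldson's proof of the Lefschetz theorem. On $X\setminus D$ put $\psi=-\log|s|$, and write $\nabla s=a\otimes s$. Then $da=-ik\w$ and $d\psi=-\operatorname{Re}a$. From $a\circ J=ia-2ia^{0,1}$ we obtain
\begin{equation}\label{eq:levi}
-d(d\psi\circ J)=k\w+2\operatorname{Im}d(a^{0,1}).
\end{equation}
At a critical point of $\psi$ the form $a$ is imaginary, so $|\bd s|=|\db s|$ and Lemma \ref{lem:key} applies. In particular the critical set is compact. As $a^{0,1}=\db s/s$, on this set
\[
|d(a^{0,1})|\leq C\left(\frac{|\nabla\db s|}{|s|}+\frac{|\nabla s|\,|\db s|}{|s|^2}\right)\leq Ck^{-1/2}.
\]
Hence, for large $k$, the two-form \eqref{eq:levi} is positive on complex lines near the critical set. A $C^2$-small perturbation supported there makes $\psi$ a Morse function and keeps this property. At a critical point, the value of $-d(d\psi\circ J)$ on $(v,Jv)$ is
\[
\operatorname{Hess}\psi(v,v)+\operatorname{Hess}\psi(Jv,Jv).
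\]
So a subspace on which the Hessian is negative definite contains no complex line, and the index of $\psi$ is at most $m$.

Consider now the function $e^{-2\psi}$, which equals $|s|^2$ near $D\cup\bd X$. It has a Morse--Bott minimum along $D$. By (T3), for large $k$ it attains its maximum exactly on $\bd X$, which is a regular level. Its other critical points have index at least $m$. Up to homotopy, $X$ is therefore obtained from $D$ by attaching cells of dimension at least $m=n+1$.
\end{proof}

\section{Prescribing a connected summand}

From now on $N$ is balanced, and $X$ is built from a stable complex structure with $c_n[N]=\chi(N)-2$. We fix one value of $k$, together with $s$, $D$ and $p$ as in Theorem \ref{thm:hypersurface}.

Choose $R>3$ so large that all spheres of radius at least $R$ are transverse to $V(p)$, and $V(p)\cap U_R$ is a tubular neighborhood of $\Sigma:=V(p)\cap H_\infty$. Put
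\[
W:=D\cap X_R,\qquad M:=V(p)\cap B_R .
\]
These manifolds have the same boundary. Since the set of generic polynomials is connected, $M$ is diffeomorphic to the Milnor fibre $M_k$. Thus $M$ is $(n-1)$-connected and $\bd M$ is $(n-2)$-connected \cite{Mi}.

\subsection*{The stable diffeomorphism type}

We compare $W$ with $N\# M$ by means of the following theorem. A {\bf normal $(n-1)$-smoothing} of a manifold in a fibration $\mathcal B\to BO$ is an $n$-connected lift of its stable normal Gauss map. The fibration is {\bf $(n-1)$-universal} if its fibre is connected and has no homotopy in degrees $\geq n$.

\begin{theorem}[{Kreck \cite[\S4, Theorem 2]{Kr}}]\label{thm:kreck}
Let $W$ and $W_0$ be compact connected $2n$-manifolds with the same boundary. Suppose they have normal $(n-1)$-smoothings in an $(n-1)$-universal fibration $\mathcal B$, which agree on the boundary and are $\mathcal B$-bordant relative to it. Then, for some $\ell,\ell'\geq0$, the identity of the boundary extends to a diffeomorphism
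\[
W\#\ell(\s^n\times\s^n)\longrightarrow W_0\#\ell'(\s^n\times\s^n).
\]
\end{theorem}

\begin{lemma}\label{lem:affine}
The inclusion $W\to X_R$ is $n$-connected.
\end{lemma}

\begin{proof}
Since $n\geq3$, the spaces $\bd M$, $\Sigma$, $\bd B_R$ and $H_\infty$ are connected and simply connected. So $W$ is connected, and van Kampen's theorem gives $\pi_1W\cong\pi_1D$ and $\pi_1X_R\cong\pi_1X$. By Theorem \ref{thm:hypersurface}(4), the inclusions identify all these groups with one group $\Gamma$.

Take homology with coefficients in $\Z[\Gamma]$. As $D$ is transverse to $H_\infty$, the Thom isomorphism identifies $H_i(D,W)\to H_i(X,X_R)$ with
\[
H_{i-2}(\Sigma;\Z)\otimes\Z[\Gamma]\longrightarrow H_{i-2}(H_\infty;\Z)\otimes\Z[\Gamma].
\]
By the classical Lefschetz theorem, this map is bijective for $i\leq n$ and surjective for $i=n+1$. The map $H_i(D)\to H_i(X)$ is bijective for $i<n$ and surjective for $i=n$. By the five lemma, $H_i(W)\to H_i(X_R)$ is also bijective for $i<n$ and surjective for $i=n$. The relative Hurewicz theorem, applied to the universal covers, finishes the proof.
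\end{proof}

\begin{proposition}\label{prop:stable}
For some $\ell\geq0$, the identity of $\bd W=\bd M$ extends to a diffeomorphism
\[
W\#\ell(\s^n\times\s^n)\longrightarrow N\# M\#\ell(\s^n\times\s^n).
\]
\end{proposition}

\begin{proof}
\emph{A model for $N\# M$.} By the disc theorem there is a diffeomorphism $\varphi$ of $B_R$, supported in the interior, such that $p\circ\varphi$ is a positive multiple of $w$ on the chart used to form the connected sum. The gluing map \eqref{eq:neck} multiplies $w$ by a positive function. Hence the function $w$ on $N\times\cD^2$ and the function $p\circ\varphi$ on $B_R$ are positive multiples of each other on the neck. A partition of unity patches them to a function $f_0:X_R\to\C$ with regular zero set
\[
W_0=N\#\varphi^{-1}(M)\cong N\# M .
\]
We have $f_0=p$ near $\bd B_R$, and $f_0=u$ on $Y$.

The map $\rho:X_R\to N$ is $(2n+1)$-connected, since $X_R$ is the complement of an open ball in $N\times\cD^2$. Its restriction to $W_0$ collapses the $(n-1)$-connected summand $M$, and is therefore $n$-connected. So the inclusion $W_0\to X_R$ is $n$-connected.

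\emph{The bordism.} Multiplying $s|_{X_R}$ by a positive function, we obtain $f_1:X_R\to\C$ with regular zero set $W$, such that $f_1=p$ near $\bd B_R$ and $f_1=u$ on $Y$. This is where the phase $u$ is used. Perturb the linear homotopy from $f_0$ to $f_1$, away from the boundary of $X_R\times[0,1]$, so that it is transverse to zero. Its zero set $T\subset X_R\times[0,1]$ misses $Y\times[0,1]$. It is a bordism from $W_0$ to $W$ relative to the boundary, with trivialized normal bundle.

Let $X_R\to\mathcal B\to BO$ be the Moore--Postnikov factorization of the stable normal Gauss map of $X_R$, with the first map $n$-connected and $\mathcal B$ an $(n-1)$-universal fibration. The trivialization identifies the stable normal bundle of $T$ with the pullback of that of $X_R$. Hence $T$ is a $\mathcal B$-bordism. By the previous step and Lemma \ref{lem:affine}, it induces normal $(n-1)$-smoothings on $W_0$ and $W$. So Theorem \ref{thm:kreck} applies. To see that $\ell=\ell'$, it remains to prove that $\chi(W)=\chi(W_0)$.

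\emph{The Euler characteristic.} Let $D_0=W_0\cup(V(p)\cap U_R)\cong N\# V_k$. By Theorem \ref{thm:hypersurface}(3), the symplectic orientation of $D$ is its orientation as a zero set. The bordism $T$ then shows that $D$ and $D_0$ are homologous in $X$. Therefore
\[
\rho_*[D]=[N],\qquad\kappa_*[D]=[V_k].
\]
By Proposition \ref{prop:ambient}(3) and Theorem \ref{thm:hypersurface}(3), the total Chern class of the symplectic manifold $D$ is the restriction of
\[
\rho^*c(N)\cdot\kappa^*\frac{(1+h)^{m+1}}{1+kh}.
\]
Mixed products of classes of positive degree vanish, because $(\rho,\kappa)$ factors through $N\vee\CP^m$. As $N$ is balanced,
\[
\chi(D)=c_n[D]=c_n[N]+\chi(V_k)=\chi(N)+\chi(V_k)-2=\chi(D_0).
\]
Removing the common piece $V(p)\cap U_R$ gives $\chi(W)=\chi(W_0)$.
\end{proof}

\subsection*{Raising the degree}

We have no control on $\ell$, and for a general fundamental group we cannot expect to cancel the summands $\s^n\times\s^n$. Instead we create them in $U_R$, where the geometry is algebraic. Let $G$ be the complement of an open ball in $\s^n\times\s^n$.

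\begin{lemma}\label{lem:runge}
Let $\delta>0$. For every sufficiently large $d$ there is a generic polynomial $q$ of degree $d$ such that $\|q-p\|_{C^1(B_{R+1})}<\delta$ and $\{q=0\}\setminus B_{R+1}$ contains $\ell$ disjoint copies of $G$. Here the norm is the Euclidean one.
\end{lemma}

\begin{proof}
Consider $f=z_1^3+z_2^7+z_3^2+\dots+z_m^2-1$. Its zero set is parallelizable and $(n-1)$-connected, with $n$-th homology of rank $12$. It is the interior of a compact manifold bounded by a homotopy sphere \cite{Br,Mi}, so its intersection form is unimodular. If $n$ is even, the form is even and its rank is not divisible by $8$. It is therefore indefinite, and contains a hyperbolic pair. If $n$ is odd, there is a hyperbolic pair on which the Kervaire quadratic form vanishes, because the rank is at least $4$. In both cases the pair is represented by embedded spheres with trivial normal bundles \cite{KM}. By the Whitney trick they can be made to meet transversally in a single point. A regular neighborhood of their union is a copy of $G$. Let $B'\subset\C^m$ be a closed ball containing this copy in its interior.

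Choose vectors $v_1,\dots,v_\ell$ such that the balls $B_{R+1},B'+v_1,\dots,B'+v_\ell$ project to disjoint discs $\Delta_0,\dots,\Delta_\ell$ in the $z_1$-axis. By Runge's theorem there are polynomials $a_j(z_1)$ which are arbitrarily close to $1$ near $\Delta_j$ and to $0$ near the other discs. Then
\[
\widehat q(z)=a_0(z_1)\,p(z)+\sum_{j=1}^{\ell}a_j(z_1)\,f(z-v_j)
\]
is arbitrarily $C^1$-close to $p$ on $B_{R+1}$, and to $f(z-v_j)$ on $B'+v_j$. A compact piece of a regular zero set persists under $C^1$-small perturbations. So the zero set of $\widehat q$ contains a copy of $G$ in each $B'+v_j$. For any $d\geq\deg\widehat q$, take for $q$ a generic polynomial of degree $d$ sufficiently close to $\widehat q$.
\end{proof}

\begin{proof}[Proof of Theorem B(a)]
Let $\beta:\C^m\to[0,1]$ vanish near $B_R$ and equal one outside $B_{R+1}$. For $q$ as in Lemma \ref{lem:runge} and $t\in[0,1]$, set
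\[
q_t:=p+\big(t+(1-t)\beta\big)(q-p).
\]
Then $q_1=q$, while $q_0=p$ near $B_R$, and every $q_t$ equals $q$ outside $B_{R+1}$. The polynomial $p$ has no critical point on its zero set. So, if $\delta$ is small, $|\db q_t|<|\bd q_t|$ at every zero of $q_t$, for the Fubini--Study metric. The closures of the zero sets of the $q_t$ thus form an isotopy of symplectic submanifolds of $\CP^m$, fixed near $H_\infty$. For $t=1$ the submanifold is $V(q)$. For $t=0$ it is $M\cup E$, where $E$ denotes its part in $U_R$. Hence
\[
M\cup E\cong V_d .
\]

Now regard $E$ as a subset of $U_R\subset X$. Near $\bd B_R$ both $W$ and $E$ lie in $V(p)$. Therefore
\[
D':=W\cup E
\]
is a closed symplectic submanifold of $X$. The manifold $E$ is connected, because $M\cup E$ and $\bd M$ are. It contains $\ell$ disjoint copies of $G$, so $E=E'\#\ell(\s^n\times\s^n)$ for some $E'$ with the same boundary. Slide these summands into $W$, apply Proposition \ref{prop:stable}, and slide them back:
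\begin{align*}
D'&\cong\big(W\#\ell(\s^n\times\s^n)\big)\cup E'\\
&\cong\big(N\# M\#\ell(\s^n\times\s^n)\big)\cup E'\\
&\cong N\#(M\cup E)\ \cong\ N\# V(q).
\end{align*}
The sliding can be done along paths which avoid $H_\infty$. So this diffeomorphism is the identity near $\Sigma_d:=V(q)\cap H_\infty$. The form $\frac1{2\pi}\w|_{D'}$ represents $c_1(L)|_{D'}$, which is Poincar\'e dual to $\Sigma_d$. This is the hyperplane class.
\end{proof}

\begin{proof}[Proof of Theorem C]
Take $R'$ so large that the diffeomorphism above is the identity on $D'\cap U_{R'}$, and that all spheres of radius at least $R'$ are transverse to $V(q)$. Then
\[
D'\cap X_{R'}\cong N\#\big(V(q)\cap B_{R'}\big),
\]
and $\lambda$ restricts to a primitive of the symplectic form on this manifold. Near its boundary the manifold is a complex hypersurface, and the Liouville field is a positive multiple of the gradient of $|z|^2$. So it is a Liouville domain, and the contact structure on its boundary is the field of complex tangencies. Join $q$ to $z_1^d+\dots+z_m^d-1$ through generic polynomials. After enlarging $R'$, the theorems of Ehresmann and Gray identify $V(q)\cap B_{R'}$ with $M_d$, by a map which is a contactomorphism on the boundary.
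\end{proof}

\subsection*{Creating a singular locus}

We now pass to $b$-symplectic structures and prove the remaining statements.

\begin{proof}[Proof of Theorem B(b)]
A neighborhood $O$ of $\Sigma_d$ in $D'$ is an open subset of the K\"ahler manifold $V(q)$. Choose a linear form $z'$ whose zero set is transverse to $\Sigma_d$, and blow up the complex submanifold $\Sigma_d\cap\{z'=0\}\subset O$. The result is diffeomorphic to $N\#\widetilde V_d$. As in the usual K\"ahler blow-up, add to the pullback of $\w$ a small multiple of a curvature form of the dual of the exceptional line bundle, supported over a compact subset of $O$. This gives a symplectic form which is K\"ahler over $O$.

The proper transform of $\Sigma_d$ is isomorphic to $\Sigma_d$, and is a regular fibre of the holomorphic map $[z_0:z']$. It is therefore a symplectic hypersurface with trivial normal bundle. By the symplectic neighborhood theorem it has a neighborhood $\Sigma_d\times\{x^2+y^2<\varepsilon\}$ on which the Poisson bivector is $\pi_{\Sigma_d}+\bd_x\wedge\bd_y$. Following Cavalcanti \cite[\S5]{Cav}, replace it by
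\[
\pi_{\Sigma_d}+\phi(x^2+y^2)\,\bd_x\wedge\bd_y ,
\]
where $\phi:[0,\varepsilon]\to\R$ equals one near $\varepsilon$ and has exactly one zero, which is simple and lies in $(0,\varepsilon)$. The new bivector is a product of Poisson structures. It is $b$-symplectic, with singular locus $\Sigma_d\times\s^1$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Assume (i), and take $N'$ as in Lemma \ref{lem:balanced}(b). Theorem B gives (ii) with $Q=N'\# V_d$, and (iii) with $Q=N'\#\widetilde V_d$. Both manifolds are simply connected, and $\Sigma_d\times\s^1$ is connected.

Conversely, (ii) and (iii) each imply that $N\# Q$ is stably complex; for (iii) this is \cite[Lemma 3.1]{FMM}. The complement of an open ball in $N$ is then stably complex, and Lemma \ref{lem:destabilize} gives (i).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
An oriented six-manifold is almost complex exactly when it is spin$^c$, and this property passes to connected summands. So (a) and (b) follow from Lemma \ref{lem:balanced}(a) and Theorem B. In (c), the given manifold embeds in the complement of a ball in its double. The double is stably complex, so Lemma \ref{lem:destabilize} and Theorem A apply to it.
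\end{proof}

\begin{remark}[Dimension four]
Proposition \ref{prop:ambient} and Theorem \ref{thm:hypersurface} also hold for $n=2$, with the same proofs. In the proof of Theorem B, the assumption $n\geq3$ enters in Lemma \ref{lem:affine}, and in the use of the Whitney trick in Lemma \ref{lem:runge}. The latter lemma is false for $n=2$, since by \cite{Ta} a projective surface of large degree has no summand $\s^2\times\s^2$.
\end{remark}

\begin{remark}[The size of the second summand]
The proof gives no bound for $d$ in terms of $N$. It also leaves open whether the second summand can be omitted when $N$ is almost complex and already has a class $a\in H^2(N;\R)$ with $a^n>0$.
\end{remark}

\end{document}
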